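\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\UD}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\clS}{\mathcal S}
\newcommand{\K}{\mathcal K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Zalcman's conjecture for large indices]{Coefficients of univalent functions: stability in de Branges' theorem and Zalcman's conjecture for large indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study nonlinear coefficient functionals on the class $\clS$ of univalent functions $f(z)=z+a_2z^2+\ldots$ in the unit disk. We prove that Zalcman's conjecture $|a_n^2-a_{2n-1}|\le(n-1)^2$ holds on the whole of $\clS$ for every $n\ge N_0$, where $N_0$ is an absolute constant. In fact, the Koebe function maximizes $|\lambda a_n^2-a_{2n-1}|$ as soon as $\lambda\ge C(\log n)/n$, and this order is exact. The proof rests on a stability form of de Branges' theorem that is uniform in $n$. We also consider the estimate $|a_n|\le 2k/(n-1)$ for functions with a $k$-quasiconformal extension, which Gumenyuk and Hotta disproved for $n=3$. It becomes true and sharp, for all $n$ and $k$, when a suitable polynomial in the preceding coefficients is added to $a_n$.
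\end{abstract}

\maketitle

\section{Introduction}
Let $\clS$ be the class of univalent functions $f(z)=z+a_2z^2+\ldots$ in $\UD:=\{z:|z|<1\}$. Let $\clS_k$, $0<k<1$, consist of those $f\in\clS$ that extend to $k$-quasiconformal automorphisms of $\C$. Loewner's parametric method turns coefficient problems into control problems. Its best known product is de Branges' theorem \cite{dB} that $|a_n|\le n$, with equality only for rotations of the Koebe function $\K(z):=z/(1-z)^2$.

Gumenyuk and Hotta \cite{GH} applied the method to $a_3$ in Becker's subclass of $\clS_k$. They found that the bound $|a_n|\le2k/(n-1)$, stated for small $k$ by Krushkal \cite{Kr1}, fails for $n=3$. Their upper estimate in $\clS_k$ comes from the Fekete\,--\,Szeg\H{o} inequality for $\lambda a_2^2-a_3$. The central question about the higher analogues of this functional is \textsl{Zalcman's conjecture}:
\begin{equation}\label{Z}
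|a_n^2-a_{2n-1}|\le(n-1)^2\qquad\text{for all }f\in\clS\text{ and }n\ge2.
\end{equation}
It implies the Bieberbach conjecture, see \cite{BT}. Ma \cite{Ma2} proposed the more general inequality $|a_la_n-a_{l+n-1}|\le(l-1)(n-1)$.

Inequality \eqref{Z} is classical for $n=2$. It is known for starlike and typically real functions \cite{BT}, and for close-to-convex functions when $n\ge4$ \cite{Ma1}. Efraimidis and Vukoti\'c \cite{EV} deduced from Hayman's regularity theorem that it holds for $n\ge n_0(f)$, with a threshold depending on the function. Krushkal published proofs for $3\le n\le6$, see \cite{Kr2}, and has announced the general case by Teichm\"uller space methods \cite{Kr3,Kr4}. To our knowledge these announcements have not been independently confirmed, and the conjecture is commonly quoted as open. We make no use of them.

In Sect.\,\ref{S3} we prove \eqref{Z} for all $n$ above an absolute constant, and Ma's inequality for large $n$ and $C\log n\le l\le n$; see Theorem~\ref{T1}. Our inequality is stronger than \eqref{Z}: it holds with $a_n^2$ replaced by $\lambda a_n^2$ for $\lambda$ as small as $C(\log n)/n$, which is the exact order. The threshold for $n$ is effective but large, and we have not computed it. Finitely many cases of \eqref{Z} are therefore \emph{not} settled here.

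The main step is Theorem~\ref{T2}. It says that if $|a_n|$ is close to $n$, then the coefficients up to index $2n$ are close to those of a rotation of $\K$, with an error that is linear in $n-|a_n|$ and has the best possible dependence on $n$. Its proof occupies Sect.\,\ref{S4} and \ref{S5}. In Sect.\,\ref{S6}, which is independent of the rest, we return to $\clS_k$ and find a correct form of the estimate disproved in \cite{GH}.

We write $a\lesssim b$ or $a=O(b)$ if $|a|\le Cb$ with an absolute constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\section{Loewner's equation and Milin's functional}\label{S2}
For $f\in\clS$ write $\log(f(z)/z)=2\sum_{j\ge1}\gamma_jz^j$ and put
$$
J_m:=\sum_{j=1}^{m-1}(m-j)\Big(\frac1j-j|\gamma_j|^2\Big),\qquad
A(r,f):=\sum_{j\ge1}\Big(\frac1j-j|\gamma_j|^2\Big)r^j .
$$
Thus $\K(r)A(r,f)=\sum_mJ_mr^m$.

\begin{result}[Lebedev\,--\,Milin, see {\cite[Ch.\,5]{Du}}; de Branges \cite{dB}]\label{TA}
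For $f\in\clS$ and $m\ge2$ we have $J_m\ge0$ and $|a_m|\le m\exp(-J_m/m)$. Moreover, $|a_m|=m$ only for rotations of $\K$.
\end{result}

Single-slit mappings are dense in $\clS$. Each of them is the initial element of a Loewner chain $f_t(z)=e^tz+\ldots$ satisfying
$$
\partial_tf_t=zf_t'\,p(z,t),\qquad p(z,t):=\frac{1+\kappa(t)z}{1-\kappa(t)z},
$$
with $\kappa$ continuous and $|\kappa|=1$; see \cite[Ch.\,3]{Du}. Let $\gamma_j(t)$ be the logarithmic coefficients of $g_t:=e^{-t}f_t\in\clS$, and let $u_j:=d\gamma_j/dt$. Then
\begin{equation}\label{u}
p\,\frac{zf_t'}{f_t}=1+2\sum_{j\ge1}u_jz^j,\qquad
u_j=\kappa^j+2\sum_{0<\nu<j}\nu\gamma_\nu\kappa^{j-\nu}+j\gamma_j .
\end{equation}

Define $\varphi_t:\UD\to\UD$ by $\K\circ\varphi_t=e^{-t}\K$. Then $\partial_t\varphi_t=-\varphi_t\,q(\varphi_t)$, where $q(z):=(1-z)/(1+z)$. Since $\Re q(z)\ge q(|z|)$, we have $|\varphi_t(z)|\le\varphi_t(|z|)$. For $j\ge0$ set
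$$
G_j(z,t):=\K(z)\,q(\varphi_t(z))\,\varphi_t(z)^j=:\sum_{m>j}\Lambda_j^m(t)z^m ,
$$
and $\Lambda^m_j:=0$ for $j\ge m$. Note that
\begin{equation}\label{G0}
G_0(z,t)=\frac{\K(z)}{\sqrt{1+4e^{-t}\K(z)}}=\frac{z}{(1-z)\sqrt{(1-z)^2+4e^{-t}z}} .
\end{equation}
Below $U_m$ and $P_m$ are the Chebyshev polynomials of the second kind and the Legendre polynomials. The next result is Weinstein's version of de Branges' proof. We include the argument to fix the normalizations.

\begin{result}[\cite{We}]\label{TB}
The functions $\Lambda_j^m$ are non-negative, and
\begin{equation}\label{Cheb}
\Lambda_0^m(t)+2\sum_{j\ge1}\Lambda_j^m(t)\cos j\psi=U_{m-1}(x),\qquad x:=1-e^{-t}(1-\cos\psi).
\end{equation}
For every chain as above, every $s\ge0$ and every $r\in(0,1)$,
\begin{equation}\label{W}
\K(r)A(\varphi_s(r),g_s)=\int_s^\infty\sum_{j\ge1}G_j(r,t)|u_j|^2\,dt,\qquad
J_m=\int_0^\infty\sum_{j\ge1}\Lambda_j^m|u_j|^2\,dt .
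\end{equation}
\end{result}

\begin{proof}
Summing the Poisson kernel gives $\sum_{j\in\mathbb Z}G_{|j|}e^{ij\psi}=z/(1-2xz+z^2)$, which is \eqref{Cheb}. As in \cite{AG}, we use Gegenbauer's formula \cite[\S7.1]{AAR}:
\begin{equation}\label{Geg}
U_{m-1}=\sum_{\substack{0\le\nu<m\\ m-\nu\text{ odd}}}c_{m\nu}P_\nu,\qquad
c_{m\nu}=(2\nu+1)\frac{a!\,(1/2)_b}{(3/2)_a\,b!}\asymp\frac{2\nu+1}{\sqrt{m^2-\nu^2}},\end{equation}
where $a=(m-1+\nu)/2$ and $b=(m-1-\nu)/2$. By Legendre's addition theorem, each $P_\nu(x)$ is a cosine polynomial in $\psi$ with non-negative coefficients. Hence $\Lambda_j^m\ge0$.

Put $y_j:=1+2\sum_{1\le\nu\le j}\nu\gamma_\nu\kappa^{-\nu}$. Then $2u_j\kappa^{-j}=y_j+y_{j-1}$ and $2j\gamma_j\kappa^{-j}=y_j-y_{j-1}$, so
$$
2\tfrac{d}{dt}\big(j|\gamma_j|^2\big)=|y_j|^2-|y_{j-1}|^2,\qquad 2|j\gamma_j|^2=|y_j|^2+|y_{j-1}|^2-2|u_j|^2 .
$$
Let $\rho:=\varphi_t(r)$. When $A(\rho,g_t)$ is differentiated in $t$, the terms containing $y_j$ cancel and leave
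\begin{equation}\label{dA}
\frac{d}{dt}A(\rho,g_t)=-q(\rho)\sum_{j\ge1}|u_j|^2\rho^j .
\end{equation}
Integration gives the first formula in \eqref{W}. The second follows by taking $s=0$ and comparing coefficients.
\end{proof}

\section{Estimate of the Zalcman functional}\label{S3}

\begin{theorem}\label{T1}
There are absolute constants $C_0$ and $n_0$ with the following property. Let $n\ge n_0$, $2\le l\le n$ and $\lambda\ge C_0(\log n)/l$. Then for every $f\in\clS$,
\begin{equation}\label{main}
|\lambda a_la_n-a_{l+n-1}|\le\lambda ln-(l+n-1),
\end{equation}
with equality only for rotations of $\K$. In particular, Zalcman's inequality \eqref{Z} holds for all $n\ge N_0$, where $N_0$ is an absolute constant.
\end{theorem}

We derive this from a stability theorem. Put $d_m:=1-|a_m|/m$. Given $l$ and $n$, call an integer $m\in[2,2n]$ \textsl{admissible} unless $l$ and $n$ are both odd and $m$ is even.

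\begin{theorem}\label{T2}
There are absolute constants $C_1\ge1$ and $n_0$ with the following property. Let $n\ge n_0$ and $2\le l\le n$. Then every $f\in\clS$ has a rotation $e^{-i\theta}f(e^{i\theta}z)$ whose coefficients satisfy
\begin{equation}\label{stab}
1-\frac{\Re a_m}{m}\le C_1(d_l+d_n)\log n\qquad\text{for all admissible }m .
\end{equation}
\end{theorem}

Following Brown and Tsao \cite{BT}, one may ask for the least number $\lambda_n$ such that \eqref{main} with $l=n$ holds on $\clS$ for all $\lambda\ge\lambda_n$. Zalcman's conjecture says that $\lambda_n\le1$. Recall also the Bombieri numbers
$$
\sigma_{mn}:=\liminf_{f\to\K}\frac{n-\Re a_n}{m-\Re a_m}.
$$

\begin{corollary}\label{C1}
For large $n$ we have $\lambda_n\asymp(\log n)/n$ and $\sigma_{2n-1,n}\asymp1/\log n$. In particular, the factor $\log n$ in \eqref{stab} is of the exact order.
\end{corollary}

\begin{remark}
Comparisons between the quantities $m-\Re a_m$ for fixed indices go back to Bombieri \cite{Bo}; see also \cite{AB}. The new feature of Theorem~\ref{T2} is the sharp uniformity in $n$, for indices $m$ going beyond $n$. The parity restriction reflects the known fact that $\sigma_{mn}=0$ for even $m$ and odd $n$. Bombieri conjectured that
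$$
\sigma_{mn}=\min_\theta\frac{n\sin\theta-\sin n\theta}{m\sin\theta-\sin m\theta},
$$
and this was first disproved in \cite{GR}. For $m=2n-1$ the minimum is $\asymp1$, by \eqref{Uest} below. So the conjectured value is wrong by an unbounded factor.
\end{remark}

\begin{proof}[\textbf{Proof of Theorem~\ref{T1}}]
If $|\zeta_1|,|\zeta_2|\le1$, then $|1-\zeta_j|^2\le2(1-\Re\zeta_j)$, and therefore
\begin{equation}\label{prod}
1-\Re(\zeta_1\zeta_2)\le2(1-\Re\zeta_1)+2(1-\Re\zeta_2).
\end{equation}
Put $m:=l+n-1$, $w_j:=a_j/j$, $d:=d_l+d_n$ and $\alpha:=\lambda ln$. The indices $l,n,m$ are admissible. By Theorem~\ref{T2} and \eqref{prod},
\begin{equation}\label{triple}
1-\Re(\bar w_l\bar w_nw_m)\le10C_1d\log n ,
\end{equation}
and the left-hand side is invariant under rotations. Since $|w_lw_n|^2\le1-d/2$ and $|w_m|\le1$,
\begin{align*}
|\alpha w_lw_n-mw_m|^2&\le\alpha^2(1-d/2)+m^2-2\alpha m(1-10C_1d\log n)\\
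&=(\alpha-m)^2-\tfrac12\alpha d\,(\alpha-40C_1m\log n).
\end{align*}
With $C_0:=80C_1$ we have $\alpha>40C_1m\log n>m$, and \eqref{main} follows. Equality forces $d=0$, so Theorem~\ref{TA} identifies the extremal functions.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{C1}}]
Let $l=n$ and $m=2n-1$, and keep the above notation. Theorem~\ref{T1} gives $\lambda_n\lesssim(\log n)/n$. Apply \eqref{prod} to $|w_n|^4w_m=w_n^2\cdot\bar w_n^2w_m$, and use \eqref{triple} and $d_n\le1-\Re w_n$. This gives $1-\Re w_m\lesssim(1-\Re w_n)\log n$ for all $f\in\clS$. Hence $\sigma_{mn}\gtrsim1/\log n$.

For the reverse bounds take the spirallike functions $z(1-z)^{-1-e^{is}}\in\clS$ with $s\to0$. For them
$$
\log w_j=\sum_{\nu=2}^j\log\Big(1+\frac{e^{is}-1}{\nu}\Big)=isH_j-\frac{s^2}2V_j+o(s^2),
$$
where $H_j:=\sum_{\nu=2}^j\nu^{-1}\sim\log j$ and $V_j:=\sum_{\nu=2}^j(\nu^{-1}-\nu^{-2})\sim\log j$. Put $H:=2H_n-H_m\sim\log n$. Then
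$$
|\alpha w_n^2-mw_m|^2=(\alpha-m)^2+s^2\big[\alpha mH^2-(\alpha-m)(2\alpha V_n-mV_m)\big]+o(s^2).
$$
The bracket is positive if $m\le\alpha<mH^2/(2V_n)$. Thus $\lambda_n\ge(1-o(1))(\log n)/n$.

Finally, rotate these functions so that $a_n>0$. Then $n-a_n\sim ns^2V_n/2$ and $m-\Re a_m\sim ms^2(V_m+H^2)/2$, which shows that $\sigma_{mn}\lesssim1/\log n$.
\end{proof}

The corollary suggests a question that goes beyond the remaining cases of \eqref{Z}.

\begin{problem}
Is it true that $n\lambda_n/\log n\to1$ as $n\to\infty$?
\end{problem}

\section{Relation between Milin's functional and the maximum modulus}\label{S4}
Let $M(r,f):=\max_{|z|=r}|f(z)|$ and $E(r,f):=\log\big(\K(r)/M(r,f)\big)\ge0$. Part (a) below is the familiar basis of Hayman's regularity theorem and Bazilevich's inequality, see \cite[Ch.\,5]{Du}. Parts (b) and (c) allow us to pass from one scale to the next.

\begin{proposition}\label{P1}
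Let $f\in\clS$ and $0<r<r'<1$.
\begin{itemize}
\item[(a)] $E(r,f)\le E(r',f)$ and $A(r,f)\le E(r,f)$. If $|f(r)|=M(r,f)$, then
$$
E(r,f)=A(r,f)+\sum_{j\ge1}j|\gamma_j-1/j|^2r^j .
$$
\item[(b)] If $A(r,f)\le1/16$, then $e^{E(r,f)}-1\le16A(r,f)$.
\item[(c)] $A(r',f)\le16\,\dfrac{\K(r')}{\K(r)}\,A(r,f)$.
\end{itemize}
\end{proposition}

\begin{proof}
The identity in (a) follows from $E=2\sum(1/j-\Re\gamma_j)r^j$. After a rotation it gives $A\le E$ in general.

At a point $z$ where $M(r,f)$ is attained, $S:=zf'(z)/f(z)$ is real and $S\ge1$. We use the classical inequalities $|zf'/f|\le1/q(r)$ and $|z^2f'/f^2|\ge1-r^2$. The second is Loewner's bound $|F'(\zeta)|\ge1-|\zeta|^{-2}$ for $F(\zeta)=1/f(1/\zeta)$, see \cite[Ch.\,4]{Du}. They give
\begin{equation}\label{S}
e^{-E}/q(r)\le S\le1/q(r).
\end{equation}
The function $\log M$ is locally Lipschitz, and almost everywhere it can be differentiated with $\arg z$ frozen. Thus $r\,\partial_rE=1/q(r)-S$, while $r\K'/\K=1/q(r)$. By \eqref{S},
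\begin{equation}\label{mono}
E\ \text{ is non-decreasing, and }\ (e^{E}-1)/\K\ \text{ is non-increasing in }r .
\end{equation}
This completes (a).

For (b) we may assume that $f$ is a single-slit mapping. Let $\rho:=\varphi_t(r)$, $q:=q(\rho)$ and
$$
E(t):=E(\rho,g_t)=\log\K(r)-\log M(\rho,f_t).
$$
Evaluate $S$ and $p$ at a point where $M(\rho,f_t)$ is attained. Then $-E'(t)=S(\Re p-q)$ for a.e.\ $t$.

The value $p$ lies on the circle with diameter $[q,1/q]$, so $|p-q|^2=(1/q-q)(\Re p-q)$. Since $q\le1/S\le1$, the point $q$ is a nearest point of this circle to $1/S$. Hence $|p-q|\le2|p-1/S|$. We also have $1/q-q=4\rho/(1-\rho^2)$. By \eqref{u}, the Cauchy\,--\,Schwarz inequality and \eqref{S},
$$
-E'(t)\le\frac{1-\rho^2}{\rho S}\,|Sp-1|^2\le\frac{4(1+\rho)}{S}\sum_{j\ge1}|u_j|^2\rho^j\le8e^{E(t)}q\sum_{j\ge1}|u_j|^2\rho^j .
$$
As $E(t)\to0$ when $t\to\infty$, comparison with \eqref{dA} yields $1-e^{-E(r,f)}\le8A(r,f)$. This implies (b).

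If $A(r,f)\le1/16$, then (c) follows from (a), (b) and \eqref{mono}. Otherwise put $Y:=\K(r')/\K(r)$. The definition of $A$ gives
$$
A(r',f)\le A(r,f)+\log\frac{1-r}{1-r'}\le(1+16\log Y)A(r,f)\le16\,Y A(r,f).\qedhere
$$
\end{proof}

Next we compare the two kinds of weights in \eqref{W}. Congruences are modulo $2$.

\begin{proposition}\label{P2}
Let $j\ge1$, $t\ge0$, $m,n\ge2$, $0<r<1$ and $\tau:=1-e^{-t}$. Then
\begin{itemize}
\item[(a)] $\Lambda_j^m(t)\lesssim\dfrac{\log m}{m}\,G_j(e^{-1/m},t)$;
\item[(b)] $\sum\limits_{m\le n,\ m\equiv n}m\Lambda_j^m(t)\lesssim n^2\Lambda_j^n(t)$;
\item[(c)] $\sum\limits_{m\equiv n}\Lambda_j^m(t)r^m\ge\dfrac{r\tau}{4\tau+(1-r)^2}\,G_j(r,t)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $R:=e^{-1/m}$ and $\cos\vartheta:=1-2e^{-t}$. The radicand on the right of \eqref{G0} equals $(1-e^{i\vartheta}z)(1-e^{-i\vartheta}z)$, so $G_0(R,t)\asymp m/|1-e^{i\vartheta}R|$. On the circle $|z|=R$ we have $|1-e^{i\vartheta}R|\le2|1-z|+|1-e^{\pm i\vartheta}z|$. Therefore
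$$
|G_0(z,t)|\le\frac12\sum_\pm\frac1{|1-z|\,|1-e^{\pm i\vartheta}z|}\le\frac1{|1-e^{i\vartheta}R|}\sum_\pm\Big(\frac1{|1-z|}+\frac1{|1-e^{\pm i\vartheta}z|}\Big).
$$
The mean of the last sum over the circle is $O(\log m)$. Now use $|\varphi_t(z)|\le\varphi_t(R)$ and Cauchy's formula.

(b) By \eqref{Geg}, for $\nu<n$ with $n-\nu$ odd,
$$
\sum_{\nu<m\le n,\ m\equiv n}m\,c_{m\nu}\lesssim(2\nu+1)\sqrt n\sum_{\nu<m\le n}(m-\nu)^{-1/2}\lesssim(2\nu+1)n\lesssim n^2c_{n\nu}.
$$
Multiply by the $j$-th Fourier coefficient of $P_\nu(x)$, which is non-negative, and sum over $\nu$.

(c) The sum is at least $\frac12\big(G_j(r,t)-|G_j(-r,t)|\big)$. Put $a:=(1-r)^2$ and $b:=(1+r)^2$. By \eqref{G0} and $|\varphi_t(-r)|\le\varphi_t(r)$,
$$
1-\frac{G_j(-r,t)^2}{G_j(r,t)^2}\ge1-\frac{G_0(-r,t)^2}{G_0(r,t)^2}=\frac{\tau(b^2-a^2)}{b\,(\tau b+(1-\tau)a)}\ge\frac{4r\tau}{4\tau+a}.
$$
Since $1-y\ge(1-y^2)/2$ for real $y$, this proves (c).
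\end{proof}

\section{Stability in de Branges' theorem}\label{S5}
For odd $n$ the weights $\Lambda_j^n(t)$ with odd $j$ vanish at $t=0$. For this reason we split the time axis at a moment $t_0\asymp n^{-2}$. Before $t_0$ we treat Loewner's equation as a perturbation. After $t_0$ the results of Sect.\,\ref{S4} apply.

\begin{proof}[\textbf{Proof of Theorem~\ref{T2}}]
The assertion is preserved under locally uniform limits, so let $f$ be a single-slit mapping. The left-hand side of \eqref{stab} is at most $2$. Hence we may assume that $(d_l+d_n)\log n$ is smaller than any prescribed absolute constant. Then
$$
\delta:=\log\frac{l}{|a_l|}+\log\frac{n}{|a_n|}\le2(d_l+d_n).
$$
Put $T_m(t):=\frac1m\sum_{j\ge1}\Lambda_j^m|u_j|^2$. By Theorems~\ref{TA} and \ref{TB},
\begin{equation}\label{start}
\int_0^\infty T_m\,dt=\frac{J_m}{m},\qquad \frac{J_l}{l}\le\delta,\qquad\frac{J_n}{n}\le\delta .
\end{equation}
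Rotating the whole chain changes none of these quantities. Let $t_0:=c/n^2$, where the absolute constant $c\in(0,1/2]$ is chosen in Step~1. Until that choice is made, implied constants do not depend on $c$.

\medskip\noindent\textbf{Step 1: the interval $[0,t_0]$.}
Write $\kappa=e^{i\psi}$ and
\begin{gather*}
X(t):=\sum_{j\le2n}|j\gamma_j(t)-1|,\qquad Q_0:=\sum_{j\le2n}j|\gamma_j(t_0)-1/j|^2,\\
v_j:=\frac{1+\kappa}{1-\kappa}(1-\kappa^j),\qquad h:=\min\{|\cot(\psi/2)|,n\}.
\end{gather*}
Expressions singular at $\kappa=1$ are understood by continuity. The number $v_j$ is the value of $u_j$ in \eqref{u} when all $\nu\gamma_\nu$ equal $1$. So for $j\le2n$,
\begin{equation}\label{uv}
|u_j-v_j|\le2X,\qquad|v_j|\le4h .
\end{equation}
Since $|v_j|^2=2\cot^2(\psi/2)(1-\cos j\psi)$, formula \eqref{Cheb} gives
$$
W_m(t):=\frac1m\sum_{j\ge1}\Lambda_j^m|v_j|^2=\cot^2(\psi/2)\Big(1-\frac{U_{m-1}(x)}m\Big),
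$$
with $x$ as in \eqref{Cheb}. It also gives $\sum_{j\ge1}\Lambda_j^m\le m/2$. Hence for $m\le2n$,
\begin{equation}\label{TW}
T_m\le2W_m+4X^2,\qquad W_m\le2T_m+4X^2 .
\end{equation}

For $m\ge2$ and $-1\le x\le1$ we have
\begin{equation}\label{Uest}
1-\frac{U_{m-1}(x)}{m}\asymp
\begin{cases}\min\{1,m^2(1-x)\},&m\text{ even},\\ \min\{1,m^2(1-x^2)\},&m\text{ odd}.\end{cases}
\end{equation}
To see this, let $x=\cos\Theta$ with $0\le\Theta\le\pi/2$. If $\Theta\le\pi/m$, use $U_{m-1}(x)=\sum_{\nu=0}^{m-1}\cos(m-1-2\nu)\Theta\ge0$. If $\Theta>\pi/m$, use $|U_{m-1}(x)|\le1/\sin\Theta\le m/2$. Negative $x$ are covered by the parity of $U_{m-1}$.

We draw two conclusions from \eqref{Uest}. First,
\begin{equation}\label{Wcomp}
W_m\lesssim W_l+W_n\qquad\text{for every admissible }m .
\end{equation}
Indeed, $W_m\lesssim W_n$ if $m$ is odd, or $n$ is even, or $x\ge0$. In the remaining case $l$ is even and $x<0$, so $W_l\asymp\cot^2(\psi/2)\gtrsim W_m$.

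Second, $1-x^2\gtrsim\sin^2(\psi/2)\,(t+\cos^2(\psi/2))$ for $t\le1$. Treating the cases $\cos^2(\psi/2)\ge1/2$ and $\cos^2(\psi/2)<1/2$ separately, we get for either parity of $n$
\begin{equation}\label{Wlow}
W_n\gtrsim h^2\min\big\{1,\,n^2(t+\cos^2(\psi/2))\big\}\ge n^2t\,h^2,\qquad0\le t\le t_0 .
\end{equation}

By \eqref{uv}, $|X'|\lesssim n^2(h+X)$ almost everywhere. As $n^2t_0\le1$, Gronwall's inequality gives $X(t)\lesssim X(t_0)+n^2\int_t^{t_0}h\,ds$. Also $X(t_0)^2\lesssim n^2Q_0$. Hardy's inequality and \eqref{Wlow} now yield
$$
\int_0^{t_0}X^2dt\lesssim Q_0+n^4\int_0^{t_0}t^2h^2\,dt\lesssim Q_0+c\int_0^{t_0}W_n\,dt .
$$
On the other hand, $\int_0^{t_0}W_n\,dt\le2\delta+4\int_0^{t_0}X^2dt$ by \eqref{start} and \eqref{TW}. We fix $c$ so small that these two inequalities give $\int_0^{t_0}(X^2+W_n)\,dt\lesssim\delta+Q_0$. By \eqref{start} and \eqref{TW}, the same bound holds for the integral of $W_l$. Together with \eqref{TW} and \eqref{Wcomp}, this gives
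\begin{equation}\label{window}
\int_0^{t_0}(X^2+W_n+T_m)\,dt\lesssim\delta+Q_0\qquad\text{for every admissible }m .
\end{equation}
This holds for every rotation of the chain.

\medskip\noindent\textbf{Step 2: the interval $[t_0,\infty)$.}
Let $g:=g_{t_0}$ and
$$
I(r):=\K(r)A(\varphi_{t_0}(r),g)=\int_{t_0}^\infty\sum_{j\ge1}G_j(r,t)|u_j|^2\,dt .
$$
Since $\K\circ\varphi_{t_0}=e^{-t_0}\K$, Proposition~\ref{P1}(c) gives
\begin{equation}\label{doub}
I(r')\le16\big(\K(r')/\K(r)\big)^2I(r),\qquad r<r'.
\end{equation}
Choose an absolute constant $L\ge1$ so large that $\varepsilon:=c/(12L^2)$ satisfies $400e^{-L/2}\le\varepsilon/4$. Assume $n\ge L$, and put
$$
r:=e^{-L/n},\qquad\eta:=\varepsilon/(4e),\qquad \mu:=\eta n/L .
$$
For $t\ge t_0$ we have $\tau\ge t_0/2$, so Proposition~\ref{P2}(c) gives
$$
\varepsilon\,G_j(r,t)\le\sum_{m\equiv n}\Lambda_j^m(t)r^m .
$$
We split the sum into three ranges.

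By \eqref{G0}, $G_j(\cdot,t)/\sqrt\K$ increases on $(0,1)$. Also $\sqrt{\K(e^{-y})}=1/(2\sinh(y/2))$, and $\sinh(\eta y)\le\eta\sinh y$. So the terms with $m\le\mu$ contribute at most
$$
e\,G_j(e^{-1/\mu},t)\le e\eta\,G_j(r,t)=\tfrac\varepsilon4G_j(r,t).
$$
The terms with $\mu<m\le n$ contribute $O(n\Lambda_j^n(t))$, by Proposition~\ref{P2}(b). The terms with $m>n$ contribute at most $e^{-L/2}G_j(\sqrt r,t)$.

Multiply by $|u_j|^2$, sum over $j$ and integrate over $t\ge t_0$. We obtain
$$
\varepsilon I(r)\le\tfrac\varepsilon4I(r)+O(nJ_n)+e^{-L/2}I(\sqrt r).
$$
Here $\K(\sqrt r)/\K(r)=4\cosh^2(L/4n)\le5$, so $I(\sqrt r)\le400I(r)$ by \eqref{doub}. The first and last terms can thus be absorbed, and $I(r)\lesssim n^2\delta$.

Put $R:=\varphi_{t_0}(e^{-1/(2n)})$. A second application of \eqref{doub} gives $A(R,g)\lesssim\delta$. Since $\delta$ is small, Proposition~\ref{P1}(b) gives
$$
E(R,g)\lesssim\delta .
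$$
Rotate the chain so that $|g(R)|=M(R,g)$. We have $R\ge e^{-1/n}$, because $\K(e^{-1/n})\le\frac14\K(e^{-1/(2n)})\le\K(R)$. So Proposition~\ref{P1}(a) shows that
\begin{equation}\label{Q0}
Q_0\lesssim\delta .
\end{equation}
For $2\le m\le2n$, Propositions~\ref{P2}(a) and \ref{P1}(a) give
$$
\int_{t_0}^\infty T_m\,dt\lesssim\frac{\log m}{m^2}\,I(e^{-1/m})\le E(R,g)\log m\lesssim\delta\log n .
$$
Combining this with \eqref{window} and \eqref{Q0}, we get
\begin{equation}\label{Jm}
J_m\lesssim m\,\delta\log n\qquad\text{for every admissible }m .
\end{equation}

\medskip\noindent\textbf{Step 3: the logarithmic coefficients of $f$.}
For $t\le t_0$ let $b(t):=\cot(\psi/2)$ if $|\cos(\psi/2)|\le1/n$, and $b(t):=0$ otherwise. Then $|b|\le2/n$. Since $|\kappa^j-(-1)^j|\le2j|\cos(\psi/2)|$, inequalities \eqref{uv} and \eqref{Wlow} show that
$$
u_j=ib\,(1-(-1)^j)+O\big(\sqrt{W_n}+X\big),\qquad j\le2n .
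$$
Put $\beta:=-\int_0^{t_0}b\,dt$. This is a real number with $|\beta|\le n^{-3}$. By \eqref{window} and \eqref{Q0}, the integral of the error term over $[0,t_0]$ is $O(\sqrt\delta/n)$. Using \eqref{Q0} once more, we find
$$
\gamma_j(0)=\frac1j+i\beta-i\beta(-1)^j+\epsilon_j',\qquad\sum_{j\le2n}j|\epsilon_j'|^2\lesssim\delta .
$$
Rotate $f$ again, so that $\gamma_j(0)$ is multiplied by $e^{-ij\beta}$. This removes the term $i\beta$ at the cost of an error $O(j\beta^2)$. As $n^4\beta^4\le\beta^2$, the coefficients of the rotated function satisfy
\begin{equation}\label{eps}
\epsilon_j:=\gamma_j-\frac1j=-i\beta(-1)^j+\epsilon_j'',\qquad Q:=\sum_{j\le2n}j|\epsilon_j''|^2\lesssim\delta+\beta^2 .
\end{equation}
We shall prove \eqref{stab} for this rotation.

\medskip\noindent\textbf{Step 4: the Taylor coefficients of $f$.}
Let $D:=(\delta+\beta^2)\log n$. By our assumptions $D\le1$ for large $n$. Put $\Pi(z):=\sum_{j\le2n}\epsilon_jz^j$. By \eqref{eps} and the Cauchy\,--\,Schwarz inequality, in $\UD$ we have
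$$
|\Pi(z)|\lesssim\frac{|\beta|}{|1+z|}+\sqrt D\qquad\text{and}\qquad|\Pi(z)|\lesssim n|\beta|+\sqrt D\lesssim1 .
$$
For $m\le2n$, the number $a_m$ is the $m$-th Taylor coefficient of $\K e^{2\Pi}$. On the circle $|z|=e^{-1/m}$, both $|\K|$ and $|\K|\,|1+z|^{-2}$ have mean $O(m)$. Writing $e^{2\Pi}=1+2\Pi+O(|\Pi|^2)$ in Cauchy's formula, we get
$$
a_m=m+2\sum_{j<m}(m-j)\epsilon_j+O(mD).
$$
The sum is $O(m\sqrt D)$, because $|\sum_{j<m}(m-j)(-1)^j|\le m$. Moreover, $2\Re\epsilon_j=-(1/j-j|\gamma_j|^2)-j|\epsilon_j|^2$. Therefore
\begin{equation}\label{exp}
|a_m-m|\lesssim m\sqrt D,\qquad m-\Re a_m=J_m+B_m+O(mD),
\end{equation}
where $B_m:=\sum_{j<m}(m-j)j|\epsilon_j|^2$.

It remains to estimate $\beta$. Since $|a_n|\ge ne^{-\delta}$,
$$
2n(n-\Re a_n)=|a_n-n|^2+n^2-|a_n|^2\lesssim n^2D .
$$
As $J_n\ge0$, formula \eqref{exp} with $m=n$ gives $B_n\lesssim nD$. But \eqref{eps} gives $B_n\ge\beta^2(n^3-n)/12-nQ$. Hence $n^2\beta^2\lesssim(\delta+\beta^2)\log n$. For large $n$ this implies
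$$
n^2\beta^2\lesssim\delta\log n\qquad\text{and}\qquad D\lesssim\delta\log n .
$$
Consequently $B_m\lesssim m^3\beta^2+mQ\lesssim m\,\delta\log n$ for all $m\le2n$. Substituting this and \eqref{Jm} into \eqref{exp}, we obtain \eqref{stab}.
\end{proof}

\section{A sharp estimate in the classes $\clS_k$}\label{S6}
The estimate disproved in \cite{GH} can be repaired, with no restriction on $k$.

\begin{theorem}\label{T3}
For each $n\ge2$ there is a polynomial $R_n$, without constant and linear terms, such that for all $k\in(0,1)$ and all $f\in\clS_k$,
$$
|a_n+R_n(a_2,\ldots,a_{n-1})|\le\frac{2k}{n-1}.
$$
Equality holds for $f(z)=z(1-kz^{n-1})^{-2/(n-1)}$.
\end{theorem}

\begin{remark}
The cases $n=2$, $n=4$ and odd $n$ are classical. They follow from $|a_2|\le2$, Schiffer's bound $|b_2|\le2/3$ in the class $\Sigma$, and the Grunsky inequalities. For even $n$ we use an idea of Garabedian and Schiffer \cite{GS}: to take a branch point that is critical for a Grunsky functional and need not be an omitted value. We then average over all such points.
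\end{remark}

\begin{proof}[\textbf{Proof of Theorem~\ref{T3}}]
Let $N:=n-1$. Give $a_j$ the weight $j-1$. It suffices to find a weighted homogeneous polynomial $\Phi(a_2,\ldots,a_n)$ of weight $N$ such that $|\Phi|\le1$ on $\clS$ and $\Phi=-k$ for the function in the statement. Indeed, that function has $a_2=\ldots=a_{n-1}=0$ and $a_n=2k/N$, so the linear part of $\Phi$ is $-Na_n/2$. Lehto's Majorant Principle \cite[Ch.\,II]{Le} then gives $|\Phi|\le k$ on $\clS_k$.

For $N=1$ take $\Phi=-a_2/2$. For $N\ge2$ pass to $F(z):=1/f(1/z)+a_2=z+b_1z^{-1}+\ldots$ in $|z|>1$, and let $\Omega$ be the set omitted by $F$. If $N$ is even, let $\Phi$ be the coefficient of $z^{-N/2}$ in the composition of the Faber polynomial of degree $N/2$ with $F$. Then $|\Phi|\le1$ by Grunsky's inequality.

Now let $N=2\nu+1\ge3$. For $\omega\in\C$ there is a unique monic polynomial $\chi$ of degree $\nu$ such that $h(w):=(w-\omega)^{1/2}\chi(w)$ satisfies
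$$
H(z):=h(F(z))=z^{N/2}+O(z^{-1/2}),\qquad z\to\infty .
$$
Let $\Gamma(F,\omega)$ be the coefficient of $z^{-N/2}$ in $H$, and let $\Xi(F,\omega):=\chi(\omega)$. These are polynomials in $\omega,b_1,b_2,\ldots$ of weights $N$ and $\nu$, where $\omega$ has weight $1$ and $b_j$ has weight $j+1$. Taking $F(z)=z$ shows that $\omega^\nu$ has a positive coefficient in $\Xi$. Define $\Phi$ as the mean of $\Gamma(F,\omega)$ over the $\nu$ roots of $\Xi(F,\cdot)$. It is a polynomial of weight $N$. For $F(z)=z(1-kz^{-N})^{2/N}$ all the roots are $0$, and $\Phi=-k$. So it is enough to prove that
\begin{equation}\label{claim}
\Xi(F,\omega)=0\quad\Longrightarrow\quad|\Gamma(F,\omega)|\le1 .
\end{equation}

By compactness and rotation, there is a pair $(F,\omega)$ with $\Xi=0$ at which $|\Gamma|$ is maximal and $\Gamma>0$. If $\omega\in\Omega$, then \eqref{claim} is Grunsky's inequality for the odd univalent function $(F(z^2)-\omega)^{1/2}$. We assume $\omega\notin\Omega$ and derive a contradiction.

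Under a variation $\dot F=V\circ F$, $\dot\omega$ of any pair, the coefficient of $z^{-1}$ in $\dot HH'$ is $N\dot\Gamma/2$. The change of variable $w=F(z)$ gives
\begin{equation}\label{var}
\tfrac N2\dot\Gamma=\frac1{2\pi i}\oint h'(w)^2V(w)\,dw-\tfrac14\Xi^2\dot\omega ,
\end{equation}
where the integral is over a large circle. At the extremal pair, $h'^2$ is $w-\omega$ times the square of a polynomial.

Consider a Schiffer boundary variation $F^*=F+\lambda_\rho/(F-w_1)+O(\rho^3)$, where $w_1\in\Omega$ and $\lambda_\rho=O(\rho^2)$. Let $\omega^*$ be a root of $\Xi(F^*,\cdot)$ nearest to $\omega$. On the segment $[\omega,\omega^*]$ we have $|\Xi(F^*,\cdot)|\le2^\nu|\Xi(F^*,\omega)|=O(\rho^2)$. Here the constants may depend on $N$. By \eqref{var},
$$
\Gamma(F^*,\omega^*)=\Gamma(F,\omega)+\tfrac2N\lambda_\rho h'(w_1)^2+O(\rho^3).
$$
Schiffer's theorem \cite[Ch.\,10]{Du} now shows that the continuum $\Omega$ is a finite union of arcs on which $h'(w)^2dw^2>0$. Since $\omega\notin\Omega$, the function $h$ has a single-valued branch near $\Omega$, and $\Im h$ is constant on $\Omega$. By reflection, $H$ is single-valued and holomorphic near $\partial\UD$. On $\partial\UD$ the function $zH'$ is purely imaginary and has mean zero.

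Rotate the variable $z$ so that $F^{-1}(\omega)=1/r$ with $0<r<1$. Put
$$
s(z):=\sqrt{(1-rz)(1-r/z)},\qquad \xi:=\tfrac12(r+1/r)>1 ,
$$
with $s>0$ on $\partial\UD$. The function $zH'/(is)$ is single-valued and holomorphic in $1\le|z|<\infty$, and it is real on $\partial\UD$. At infinity it equals $Cz^\nu(1-2\xi/z+z^{-2})^{-1/2}+O(1/z)$ for some $C\ne0$. By reflection and the generating function of the Legendre polynomials, $C$ is real and
$$
zH'(z)=iC\,s(z)\sum_{|j|\le\nu}P_{\nu-|j|}(\xi)z^j .
$$
Expand $s(e^{i\theta})=\sqrt{1+r^2}\,(1-\xi^{-1}\cos\theta)^{1/2}$ in powers of $\cos\theta$. This shows that the Fourier coefficients $s_j$ of $s$ satisfy $s_j\le0$ for $j\ne0$. Also $0<P_0(\xi)\le P_1(\xi)\le\ldots$, since $\xi>1$. So the mean of $zH'/(iC)$ over $\partial\UD$ is
$$
\sum_{|j|\le\nu}s_jP_{\nu-|j|}(\xi)\ge P_\nu(\xi)\sum_{j\in\mathbb Z}s_j=P_\nu(\xi)(1-r)>0 .
$$
This contradiction proves \eqref{claim} and the theorem.
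\end{proof}

\begin{thebibliography}{AAR}

\bibitem[AB]{AB} D. Aharonov and D. Bshouty, \emph{A problem of Bombieri on univalent functions}, Comput. Methods Funct. Theory \textbf{16} (2016), 677--688.

\bibitem[AAR]{AAR} G.\,E. Andrews, R. Askey and R. Roy, \emph{Special Functions}, Cambridge Univ. Press, 1999.

\bibitem[AG]{AG} R. Askey and G. Gasper, \emph{Positive Jacobi polynomial sums, II}, Amer. J. Math. \textbf{98} (1976), 709--737.

\bibitem[Bo]{Bo} E. Bombieri, \emph{On the local maximum property of the Koebe function}, Invent. Math. \textbf{4} (1967), 26--67.

\bibitem[dB]{dB} L. de Branges, \emph{A proof of the Bieberbach conjecture}, Acta Math. \textbf{154} (1985), 137--152.

\bibitem[BT]{BT} J.\,E. Brown and A. Tsao, \emph{On the Zalcman conjecture for starlike and typically real functions}, Math. Z. \textbf{191} (1986), 467--474.

\bibitem[Du]{Du} P.\,L. Duren, \emph{Univalent Functions}, Springer, 1983.

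\bibitem[EV]{EV} I. Efraimidis and D. Vukoti\'c, \emph{Applications of Livingston-type inequalities to the generalized Zalcman functional}, Math. Nachr. \textbf{291} (2018), 1502--1513.

\bibitem[GS]{GS} P.\,R. Garabedian and M. Schiffer, \emph{The local maximum theorem for the coefficients of univalent functions}, Arch. Rational Mech. Anal. \textbf{26} (1967), 1--32.

\bibitem[GR]{GR} R. Greiner and O. Roth, \emph{On support points of univalent functions and a disproof of a conjecture of Bombieri}, Proc. Amer. Math. Soc. \textbf{129} (2001), 3657--3664.

\bibitem[GH]{GH} P. Gumenyuk and I. Hotta, \emph{Univalent functions with quasiconformal extensions: Becker's class and estimates of the third coefficient}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3927--3942.

\bibitem[Kr1]{Kr1} S.\,L. Krushkal, \emph{Exact coefficient estimates for univalent functions with quasiconformal extension}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{20} (1995), 349--357.

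\bibitem[Kr2]{Kr2} S.\,L. Krushkal, \emph{Proof of the Zalcman conjecture for initial coefficients}, Georgian Math. J. \textbf{17} (2010), 663--681.

\bibitem[Kr3]{Kr3} S.\,L. Krushkal, \emph{Hyperbolic metrics, homogeneous holomorphic functionals and Zalcman's conjecture}, arXiv:1109.4646.

\bibitem[Kr4]{Kr4} S.\,L. Krushkal, \emph{On Zalcman's and Bieberbach conjectures}, arXiv:2601.10584.

\bibitem[Le]{Le} O. Lehto, \emph{Univalent Functions and Teichm\"uller Spaces}, Springer, 1987.

\bibitem[Ma1]{Ma1} W. Ma, \emph{The Zalcman conjecture for close-to-convex functions}, Proc. Amer. Math. Soc. \textbf{104} (1988), 741--744.

\bibitem[Ma2]{Ma2} W. Ma, \emph{Generalized Zalcman conjecture for starlike and typically real functions}, J. Math. Anal. Appl. \textbf{234} (1999), 328--339.

\bibitem[We]{We} L. Weinstein, \emph{The Bieberbach conjecture}, Internat. Math. Res. Notices 1991, no.\,5, 61--64.

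\end{thebibliography}

\end{document}
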